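\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}

\title{Curve complexes have no polyhedral CAT(0) model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a finite-index subgroup of the mapping class group of a surface of complexity at least two act on a piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many shapes. We prove that if every curve stabiliser fixes a point then so does the whole group. Hence no subdivision of the arc-and-curve complex carries an invariant metric of this kind, which answers the equivariant polyhedral form of a question of Masur and Minsky. In fact no such complex is equivariantly quasi-isometric to the curve complex. The obstruction comes from the complex geometry of moduli space.

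We also show that the mapping class group of a closed surface of genus at least three fixes a point in every Gromov hyperbolic complex of this kind, whatever its dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,p}$ be the orientable surface of genus $g$ with $p$ punctures, and let $\xi(S)=3g+p-3$. For $g\geq3$ the mapping class group $\Mod(S)$ has no proper semisimple action on a complete CAT(0) space \cite{KL,Br2}. This says nothing about its most useful actions, which are far from proper. The curve complex $\mathcal C(S)$ is hyperbolic \cite{MM}, and one would like to explain its hyperbolicity by a local curvature condition on some complex.

For $\xi(S)\geq2$ the curve complex itself will not do, because it is not contractible. When $p\geq1$ it lies in the arc-and-curve complex $\mathcal{AC}(S)$, which is contractible and quasi-isometric to it. Masur and Minsky \cite[p.~104]{MM} asked whether $\mathcal{AC}(S)$ has a CAT($\kappa$) metric for some $\kappa\leq0$.

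Webb \cite{We} proved that most arc complexes, disc complexes and free splitting complexes have no CAT(0) metric with finitely many shapes, because they satisfy no combinatorial isoperimetric inequality. Gupta \cite{Gu} found the same obstruction in the free factor complex. However, Webb also proved that $\mathcal{AC}(S)$ satisfies a linear inequality, so the obstruction vanishes there. He guessed that the answer to Masur and Minsky is nonetheless no, and singled out metrics invariant under a finite-index subgroup as the ones that would matter for the study of $\Mod(S)$ and its quotients.

In this paper a \emph{CAT(0) polyhedron} is an $M_\kappa$-polyhedral complex \cite[Chapter~I.7]{BH}, for some $\kappa\leq0$, which is CAT(0) and has finitely many isometry types of cell. It need not be locally finite. Simplicial trees, simplicial Euclidean buildings and finite-dimensional CAT(0) cube complexes are examples. Actions on polyhedra are always by cellular isometries, and need not be cocompact. For a subsurface $Y\subset S$ we write $G_Y<\Mod(S)$ for the group generated by the Dehn twists about curves in $Y$, including its boundary curves. Our main result is the following.

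\begin{thm}\label{main}
Let $\xi(S)\geq2$ and let a finite-index subgroup $\Gamma<\Mod(S)$ act on a CAT(0) polyhedron. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ fixes a point.
\item The stabiliser in $\Gamma$ of each curve fixes a point.
\item $\Gamma\cap G_Y$ fixes a point for each essential one-holed torus or four-holed sphere $Y\subset S$.
\end{enumerate}
\end{thm}

Here holes may be punctures. The bound on $\xi(S)$ is sharp, as the Farey complex with equilateral triangles shows. Curve stabilisers fix vertices of $\mathcal{AC}(S)$, while pseudo-Anosov elements fix no point of it. So we obtain

\begin{cor}\label{ac}
Let $p\geq1$ and $\xi(S)\geq2$, and let $\Gamma<\Mod(S)$ have finite index. No $\Gamma$-invariant metric makes $\mathcal{AC}(S)$, or a $\Gamma$-invariant subdivision of it, into a CAT(0) polyhedron.
\end{cor}

Unlike a combinatorial obstruction, this one cannot be removed by adding cells or by choosing another complex. Suppose that a group $G$ acts on a complex $K$. A \emph{polyhedral CAT(0) model} for $K$ is a CAT(0) polyhedron $X$, with an action of a finite-index subgroup of $G$ and a coarsely equivariant quasi-isometry $K\to X$.

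\begin{thm}\label{models}
None of the following has a polyhedral CAT(0) model.
\begin{enumerate}
\item The curve complex $\mathcal C(S)$, where $\xi(S)\geq2$.
\item The arc complex $\mathcal A(S)$, where $\xi(S)\geq2$ and $p\geq4$.
\item The disc complex of a handlebody of genus $n\geq4$.
\item The free splitting complex of $F_n$, where $n\geq4$.
\item The free factor complex of $F_n$, where $n\geq4$ is even.
\end{enumerate}
\end{thm}

The groups are $\Mod(S)$, the handlebody group and $\mathrm{Out}(F_n)$. Equivariance is essential here. The curve complex has finite asymptotic dimension \cite{BeFu}, so by work of Petyt \cite{Pe} it is quasi-isometric to a finite-dimensional CAT(0) cube complex.

For closed surfaces we can drop the hypothesis on stabilisers. Culler and Vogtmann \cite{CV} showed that $\Mod(S_{g,0})$ fixes a point in every tree when $g\geq2$. Bridson \cite{Br3} extended this to semisimple actions on complete CAT(0) spaces of dimension less than $g$. For polyhedra we show that a bound on the dimension of flats is enough. Say that $X$ \emph{almost contains} $\R^k$ if every finite subset of Euclidean $k$-space maps to $X$ with arbitrarily small additive error in the distances.

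\begin{thm}\label{closed}
Let $g\geq3$. If $\Mod(S_{g,0})$ acts on a CAT(0) polyhedron $X$ without a fixed point then $X$ almost contains $\R^{g-1}$. In particular $\Mod(S_{g,0})$ fixes a point whenever it acts on a Gromov hyperbolic CAT(0) polyhedron.
\end{thm}

Here is the idea behind Theorem~\ref{main}. We construct an equivariant harmonic map from Teichm\"uller space to the polyhedron, and show that it is pluriharmonic. If the stabiliser of a curve fixes a point then the maximum principle forces the map to have a constant limit on the boundary stratum where that curve is pinched. The strata of disjoint curves meet, and the curve complex is connected, so all these limits agree. Their common value is the fixed point.

The method goes back to Siu \cite{Si} and Sampson \cite{Sa}, to Gromov and Schoen \cite{GS} for singular targets, and to Jost and Zuo \cite{JZ} for quasi-projective domains. Lasell and Ramachandran \cite{LR} used harmonic maps that are constant on the components of a connected subvariety to study linear representations. The versions of the Siu--Sampson formula for singular targets that we know of concern buildings or complexes modelled on them \cite{GS,DM,BDM}. See also \cite{DP} for K\"ahler groups acting on cube complexes. We have no control over the links of our targets, so in Section~\ref{harm} we prove the formula that we need, using a theorem of De~Philippis and Rindler \cite{DR}. Section~\ref{fixed} contains the argument on moduli space, and Section~\ref{apps} deduces the theorems above.

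We should say what remains open. Masur and Minsky did not specify a class of metrics, and Webb's notion of finitely many shapes allows arbitrary metrics on the simplices. We do not rule out CAT(0) metrics on $\mathcal{AC}(S)$ that are not polyhedral or not invariant. Nor do we settle Brock's question, recalled in \cite{We}, about a CAT(0) analogue of the pants complex. In that complex the groups in Theorem~\ref{main}(3) have unbounded orbits.

\section{Harmonic maps to polyhedra}\label{harm}

In this section we prove the following theorem. We write $dd^c=\sqrt{-1}\,\partial\bar\partial$. The form $\Theta_u$, defined below, is the $(1,1)$-part of the metric pulled back by $u$.

\begin{thm}\label{bochner}
Let $u$ be a harmonic map from a K\"ahler manifold $(\Omega,\omega)$ of complex dimension $n\geq2$ to a CAT(0) polyhedron. Then $dd^c\Theta_u\wedge\omega^{n-2}$ is a non-negative measure. If it vanishes then $dd^c\Theta_u=0$.
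\end{thm}

\subsection{Some background}

Let $X$ be a CAT(0) polyhedron. It is complete \cite[Chapter~I.7]{BH}. After rescaling we have $\kappa\in\{0,-1\}$. After barycentric subdivision, $X$ is simplicial and has a labelling of its vertices which is injective on each simplex and is preserved by the group acting.

A group of isometries of a complete CAT(0) space fixes a point if and only if it has bounded orbits \cite[II.2.8]{BH}. In that case it fixes a point in every non-empty invariant closed convex set. It follows that having a fixed point passes to finite-index overgroups and to products of commuting subgroups.

A map $u$ from a Riemannian manifold $(\Omega,g)$ to a complete CAT(0) space is \emph{harmonic} if it locally minimises the energy of Korevaar and Schoen. We use the following standard facts.

\begin{enumerate}
\item[(H1)] The Dirichlet problem on a compact Lipschitz domain has a unique energy-minimising solution, also in the equivariant setting. A harmonic map is the solution for its own boundary values. It is locally Lipschitz, and its local Lipschitz constant on a compact set is at most $C\sqrt E$. Here $E$ is the energy on a fixed neighbourhood and $C$ depends only on the domain \cite[Sections~2.2, 2.4 and 2.7]{KS1}.

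\item[(H2)] A map of finite energy has a positive semidefinite pull-back tensor $P=P_u$, independent of $g$, and its energy density is $e=|\nabla u|^2=\mathrm{tr}_gP$. If $u$ is Lipschitz then, in coordinates, $t^{-2}d(u(x),u(x+t\alpha))^2\to P_x(\alpha,\alpha)$ as $t\to0$, for almost all $(x,\alpha)$ \cite[Sections~1.9 and 2.3]{KS1}, \cite{Ki}.

\item[(H3)] If $u$ is harmonic then $\Delta d(u,q)^2\geq2e$ as distributions for each point $q$, and $d(u,Z)$ is subharmonic for each closed convex set $Z$ \cite[Section~2]{GS}, \cite[Section~2.4]{KS1}, \cite{Fu}.

\item[(H4)] If $u$ is harmonic then $\mathrm{div}(P-\frac12eg)=0$ as distributions. This is the first variation of energy under diffeomorphisms of the domain \cite[Section~2]{GS}.

\item[(H5)] Let $u_j$ be harmonic maps with locally uniformly bounded Lipschitz constants, and fix a point $x_0$ of the domain. After passing to a subsequence, their ultralimit is a harmonic map to the ultralimit of the targets based at $u_j(x_0)$, and energy is lower semicontinuous \cite[Section~3]{KS2}.
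\end{enumerate}

The limit space used in \cite{KS2} is the closed convex hull of the image in the ultralimit. This makes no difference to (H5), since projection to a closed convex set does not increase energy.

In holomorphic coordinates we put
\[\Theta_u=\sqrt{-1}\,P(\partial_a,\partial_{\bar b})\,dz^a\wedge d\bar z^b.\]
This form is semipositive, and $\Theta_u\wedge\omega^{n-1}$ is a positive constant multiple of $e\,\omega^n$.

We also need the theorem of De~Philippis and Rindler, in the first-order case.

\begin{thm}[{\cite[Theorem~1.1]{DR}}]\label{dr}
Let $\mu$ be a vector-valued Radon measure on an open subset of $\R^m$ with $\sum_iB_i\partial_i\mu=0$, where the $B_i$ are constant matrices. Then for almost every $x$ with respect to the singular part of $|\mu|$ there is $\lambda\in\R^m\setminus\{0\}$ such that $\sum_i\lambda_iB_i\frac{d\mu}{d|\mu|}(x)=0$.
\end{thm}

\subsection{Proof of Theorem~\ref{bochner}}

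The statement is local, so we take $\Omega$ to be a small holomorphic chart, regarded as a subset of $\R^m$ with $m=2n$. The indices $i,j,k,l$ are real, the indices $a,b,c,d$ are complex, and repeated indices are summed. For a symmetric tensor $h$ with distributional coefficients put
\[\cR(h)_{ijkl}=\partial_i\partial_kh_{jl}+\partial_j\partial_lh_{ik}-\partial_i\partial_lh_{jk}-\partial_j\partial_kh_{il}.\]
Up to a factor this is the linearised curvature tensor. It takes values in the symmetric bilinear forms on $\Lambda^2\R^m$. It vanishes when $h_{ij}=\partial_iW_j+\partial_jW_i$, and it satisfies the Bianchi identity
\begin{equation}\label{bianchi}
\partial_s\cR(h)_{ijkl}+\partial_i\cR(h)_{jskl}+\partial_j\cR(h)_{sikl}=0.
\end{equation}

The coefficients of $dd^c\Theta_u$ are among the complex components of $\cR(P)$. Our plan is to show that $\cR(P)$ is a measure, and then to treat its singular and absolutely continuous parts separately. Only the last step uses that $X$ is a polyhedron. The first step is a tensor form of the Bochner inequality for $e$, for which see \cite{Fr,ZZZ}. We prove it by the familiar device of doubling the variables.

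\begin{lem}\label{measure}
We have $P\in W^{1,1}_{\mathrm{loc}}$. The distribution $g^{kl}\partial_k\partial_lP$ is a matrix of measures whose singular part is positive semidefinite. The distribution $\cR(P)$ is a measure.
\end{lem}

\begin{proof}
Put $F(x,y)=d(u(x),u(y))^2$. In a CAT(0) quadrilateral the sum of the squared diagonals is at most the sum of the squared sides. Apply this to $u(x)$, $u(x+t\alpha)$, $u(y+t\beta)$, $u(y)$, divide by $t^2$ and let $t\to0$. We obtain
\[Q_{x,y}(\alpha,\beta):=P_x(\alpha,\alpha)+P_y(\beta,\beta)+\alpha^i\beta^j\partial_{x_i}\partial_{y_j}F\geq0\]
as distributions on $\Omega\times\Omega$. Replacing $\beta$ by $-\beta$ shows that the mixed derivatives of $F$ are locally bounded functions. So $Q$ is almost everywhere a positive semidefinite quadratic form on $\R^m\oplus\R^m$, with locally bounded coefficients. Its restriction to $\alpha=\beta$ has matrix
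\begin{equation}\label{N}
N_{ij}(x,y)=P_{ij}(x)+P_{ij}(y)+\tfrac12(\partial_{y_j}\partial_{x_i}F+\partial_{y_i}\partial_{x_j}F).
\end{equation}

Choose a smooth orthonormal frame $(E_s)$, and write $\Delta=\sum_sE_s^2+V$ for a vector field $V$. On $\Omega\times\Omega$ put $\cL=\sum_s(E_s^x+E_s^y)^2+V^x+V^y$. By (H3),
\[\cL F=\Delta_xF+\Delta_yF+2\sum_sE_s^xE_s^yF\geq2\sum_sQ_{x,y}(E_s(x),E_s(y))\geq0.\]
Since $|E_s(x)-E_s(y)|\leq C|x-y|$ and $Q$ is semidefinite, it follows that locally
\begin{equation}\label{Nbound}
|N|\leq C(\cL F+|x-y|^2).
\end{equation}

Now substitute $y=x+t\alpha$. In the coordinates $(x,\alpha)$, a vector field of the form $E^x+E^y$ becomes
\[E^i(x)\partial_{x_i}+t^{-1}\big(E^i(x+t\alpha)-E^i(x)\big)\partial_{\alpha_i}.\]
As $t\to0$ this converges smoothly to $E^i\partial_{x_i}+\alpha^k(\partial_kE^i)\partial_{\alpha_i}$. Also $t^{-2}F$ converges almost everywhere, and locally boundedly, to $P_x(\alpha,\alpha)$. Hence the non-negative distributions $t^{-2}\cL F$ converge to $\mu_{ij}(x)\alpha^i\alpha^j$, where
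\[\mu_{ij}=g^{kl}\partial_k\partial_lP_{ij}+(\text{terms of order at most one in }P)\]
and all coefficients are smooth. So $\mu$ is a positive semidefinite matrix of measures. Measures and first derivatives of bounded functions lie in $W^{-1,r}_{\mathrm{loc}}$ for $1<r<m/(m-1)$. Elliptic regularity therefore gives $P\in W^{1,r}_{\mathrm{loc}}$. The lower-order terms are then locally integrable, and the first two claims follow.

A convergent family of non-negative distributions has locally bounded mass. By \eqref{Nbound}, the functions $N^t(x,\alpha)=t^{-2}N(x,x+t\alpha)$ are thus bounded in $L^1_{\mathrm{loc}}$ as $t\to0$. Apply $\cR$ to $N^t$ in the variable $\alpha$. The first term of \eqref{N} is independent of $y$ and the last is a symmetrised gradient in $y$, so
\[\cR_\alpha(N^t)=\cR(P)(x+t\alpha).\]
Pair this identity with $\eta(x)\phi(\alpha)$, where $\eta$ and $\phi$ are test functions, $\phi$ is fixed and $\int\phi=1$. Letting $t\to0$ gives $|\langle\cR(P),\eta\rangle|\leq C\sup|\eta|$ for all $\eta$ supported in a given compact set. So $\cR(P)$ is a measure.
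\end{proof}

\begin{lem}\label{singular}
The singular part of $\cR(P)$ is positive semidefinite on $\Lambda^2\R^m$.
\end{lem}

\begin{proof}
Put $W_j=g^{ik}\partial_iP_{jk}-\frac12g^{ik}\partial_jP_{ik}$. By (H4), $W_j$ is a linear combination of the entries of $P$ with smooth coefficients, so $W_j\in W^{1,1}_{\mathrm{loc}}$. Up to terms of order one in $P$ we have
\[g^{ik}\cR(P)_{ijkl}=g^{ik}\partial_i\partial_kP_{jl}-\partial_lW_j-\partial_jW_l.\]
By Lemma~\ref{measure} the left side has positive semidefinite singular part.

Let $A$ be the value of $d\cR(P)/d|\cR(P)|$ at a point which is typical for the singular part. We have just shown that $g^{ik}A_{ijkl}$ is positive semidefinite. By \eqref{bianchi} and Theorem~\ref{dr}, there is a covector $\lambda\neq0$ with
\[\lambda_sA_{ijkl}+\lambda_iA_{jskl}+\lambda_jA_{sikl}=0.\]
Hence $\Lambda^2(\ker\lambda)$ lies in the kernel of the symmetric form $A$. Let $\nu$ be a unit normal to $\ker\lambda$ for the metric $g$. Modulo $\Lambda^2(\ker\lambda)$, every bivector equals $\nu\wedge\alpha$ for some $\alpha\in\ker\lambda$. Computing the trace in an orthonormal basis containing $\nu$, we get
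\[A(\nu\wedge\alpha,\nu\wedge\alpha)=g^{ik}A_{ijkl}\alpha^j\alpha^l\geq0.\qedhere\]
\end{proof}

\begin{lem}\label{regular}
At almost every point, the density of the absolutely continuous part of $\cR(P)$ has the form
\begin{equation}\label{gauss}
2\langle H_{il},H_{jk}\rangle-2\langle H_{ik},H_{jl}\rangle+2|\kappa|(P_{ik}P_{jl}-P_{il}P_{jk}),
\end{equation}
where $H$ is a symmetric bilinear map to a Euclidean space and $g^{a\bar b}H_{a\bar b}=0$.
\end{lem}

\begin{proof}
Let $q$ be an interior point of a $k$-simplex $\sigma$ of $X$. Let $L$ be the $\kappa$-cone over the link of $\sigma$, and let $r$ denote the distance to its apex. Use Fermi coordinates along $\sigma$ in each simplex containing $\sigma$. They identify a neighbourhood of $q$ with an open subset of $\sigma\times L$, with the warped metric $f(r)^2ds_\sigma^2+ds_L^2$. Here $f=1$ if $\kappa=0$ and $f=\cosh$ if $\kappa=-1$.

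So on a small ball $B$ about a point of $u^{-1}(q)$ we may write $u=(v,w)$, where $v\colon B\to\sigma$ and $w\colon B\to L$ are Lipschitz. We now regard $r$ as a function on $B$. Then
\begin{equation}\label{split}
P=f(r)^2P_v+P_w.
\end{equation}
The set $E=\{r=0\}\subset B$ consists of all points of $B$ sent to open $k$-simplices. By the Lindel\"of property, applied once for each $k$, countably many such sets $E$ cover $\Omega$. So it is enough to consider almost every point of $E$.

First we compute $\cR(P_v)$. Regard $\sigma$ as a subset of $\R^k$, or of the hyperboloid in Minkowski space $\R^{k,1}$. Varying $v$ with $w$ fixed gives the weak equation
\[\mathrm{div}(f(r)^2\nabla v)=|\kappa|f(r)^2|\nabla v|^2v.\]
Since $f(r)$ and $v$ are Lipschitz, $\Delta v$ is bounded and $v\in W^{2,2}_{\mathrm{loc}}$. Write $\partial_i\partial_jv=H_{ij}+|\kappa|(P_v)_{ij}v$, where $H_{ij}$ is tangent to $\sigma$. Almost everywhere on $E$ the gradient of $f(r)$ vanishes, and hence so does the tangential part of $\Delta v$. The metric is K\"ahler, so this says that $g^{a\bar b}H_{a\bar b}=0$. For a smooth map to $\R^k$ or $\R^{k,1}$, differentiation gives
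\[\cR(P_v)_{ijkl}=2\langle\partial_i\partial_lv,\partial_j\partial_kv\rangle-2\langle\partial_i\partial_kv,\partial_j\partial_lv\rangle.\]
By mollification this holds for $v$. So $\cR(P_v)$ is locally integrable and is given by \eqref{gauss}, with $P_v$ in place of $P$. Note that $P_v=P$ almost everywhere on $E$.

It remains to compare $\cR(P)$ with $\cR(P_v)$. Let $x_0$ be a density point of $E$, and let $B_\rho$ be the ball of radius $\rho$ about it. Near $x_0$ the function $r$ is the distance from $u$ to a small closed ball in $\sigma$, which is convex in $X$. So $r$ is subharmonic, and
\[\sup_{B_\rho}r\leq\frac{C}{|B_{2\rho}|}\int_{B_{2\rho}}r\leq C\,\frac{|B_{2\rho}\setminus E|}{|B_{2\rho}|}\,\sup_{B_{2\rho}}r.\]
The ratio of volumes tends to zero. Iterating gives $\sup_{B_\rho}r=O(\rho^s)$ for every $s$.

Choose $\chi\colon B\to[0,1]$ with $\chi=0$ on $B_\rho$, $\chi=1$ outside $B_{2\rho}$ and $|\nabla\chi|\leq C/\rho$. Let $\chi w$ denote radial scaling in the cone, so that $|\nabla(\chi w)|\leq\chi|\nabla w|+r|\nabla\chi|$. Compare the energy of $u$ with that of $(v,\chi w)$. As $f$ is non-decreasing, we find
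\[\int_{B_\rho}|\nabla w|^2\leq\int_{B_{2\rho}}\big(2r|\nabla\chi||\nabla w|+r^2|\nabla\chi|^2\big).\]
By \eqref{split} it follows that $\int_{B_\rho}|P-P_v|=O(\rho^s)$ for every $s$. Let $\phi$ be a test function of integral one. Integrating by parts twice, we see that the pairing of $\cR(P)-\cR(P_v)$ with $\rho^{-m}\phi((x-x_0)/\rho)$ tends to zero with $\rho$. For almost every $x_0$ this limit is the density of that measure at $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bochner}]
Extend all tensors complex multilinearly. We have
\[\cR(P)_{ab\bar c\bar d}=\partial_a\partial_{\bar c}P_{b\bar d}+\partial_b\partial_{\bar d}P_{a\bar c}-\partial_a\partial_{\bar d}P_{b\bar c}-\partial_b\partial_{\bar c}P_{a\bar d}.\]
Up to a constant these are the coefficients of $dd^c\Theta_u$. Moreover $dd^c\Theta_u\wedge\omega^{n-2}$ is a positive constant multiple of $\tau\omega^n$, where $\tau=g^{a\bar c}g^{b\bar d}\cR(P)_{ab\bar c\bar d}$.

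A positive semidefinite form on $\Lambda^2\R^m$ induces a positive semidefinite Hermitian form on bivectors of type $(2,0)$, and such a form is bounded by its trace. This applies to the singular part of $\cR(P)$, by Lemma~\ref{singular}, and to the last term of \eqref{gauss}. The other two terms contribute
\[2\langle H_{a\bar d},H_{b\bar c}\rangle-2\langle H_{a\bar c},H_{b\bar d}\rangle.\]
Since $g^{a\bar b}H_{a\bar b}=0$, the trace of this tensor is $2\sum_{a,b}|H_{a\bar b}|^2$ in a unitary frame. So it too is bounded by a constant times its trace. Altogether $|\cR(P)_{ab\bar c\bar d}|\leq C\tau$ locally, as measures, which gives both claims.
\end{proof}

\subsection{Changing the K\"ahler metric}

We will use pluriharmonicity in the following form.

\begin{prop}\label{pluri}
Let $u$ be as in Theorem~\ref{bochner} and suppose that $dd^c\Theta_u=0$. Then in every holomorphic chart $u$ is harmonic for every Hermitian metric with constant coefficients. In particular $d(u,q)$ is plurisubharmonic for each $q\in X$.
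\end{prop}

\begin{proof}
Take any point of the chart as the origin, and let $\|\cdot\|$ be the given Hermitian norm. On a small ball $B$ write $\omega=dd^c\psi$ with $\psi$ comparable to $\|z\|^2$. For small $\epsilon>0$, let $\psi+\phi$ be a regularised maximum of $\psi$ and $\epsilon(1+\|z\|^2)$. Then $\phi$ is smooth, non-negative and compactly supported in $B$. The forms $\omega_t=\omega+t\,dd^c\phi$ are K\"ahler for $0\leq t\leq1$, and $\omega_1=\epsilon\,dd^c\|z\|^2$ near the origin.

Put $E_t(v)=\int_B\Theta_v\wedge\omega_t^{n-1}$. Let $u_t$ minimise $E_t$ among maps with the boundary values of $u$, and put $I(t)=E_t(u_t)$. The function $I$ is Lipschitz because $|\partial_tE_t(v)|\leq CE_t(v)$. We have $I(s)\leq E_s(u_t)$ with equality at $s=t$. So wherever $I$ is differentiable,
\[I'(t)=(n-1)\int_B\phi\,dd^c\Theta_{u_t}\wedge\omega_t^{n-2}\geq0,\]
by Theorem~\ref{bochner}. The same computation shows that $E_t(u)$ is constant, because $dd^c\Theta_u=0$. Thus $I(1)\geq I(0)=E_0(u)=E_1(u)$, and $u$ minimises $E_1$. This proves the first claim. By (H3), $d(u,q)$ is subharmonic for every constant Hermitian metric, so it is plurisubharmonic.
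\end{proof}

\section{Fixed points from the boundary of moduli space}\label{fixed}

In this section we prove the following theorem. We write $\Gamma_\gamma$ for the stabiliser in $\Gamma$ of a curve $\gamma$. It is finitely generated.

\begin{thm}\label{conn}
Let $\xi(S)\geq2$ and let a finite-index subgroup $\Gamma<\Mod(S)$ act on a CAT(0) polyhedron $X$. Suppose that each power of a Dehn twist lying in $\Gamma$ fixes a point. Let $\cV$ be a non-empty $\Gamma$-invariant set of curves spanning a connected subcomplex of $\mathcal C(S)$. If $\Gamma_\gamma$ fixes a point for each $\gamma\in\cV$, then $\Gamma$ fixes a point.
\end{thm}

\subsection{Almost fixed points and ultralimits}

We begin with two standard consequences of having finitely many shapes. They make up for the lack of local compactness.

\begin{lem}\label{almost}
There are $\delta,C>0$, depending only on $X$, with the following property. Let a group $H$ with finite generating set $\Sigma$ act on $X$, and put $\ell(x)=\max_{s\in\Sigma}d(x,sx)$. If $\ell(x)<\delta$ for some $x$ then $H$ fixes a point. If $H$ fixes a point then $d(x,\Fix H)\leq C\ell(x)$ for all $x$.
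\end{lem}

\begin{proof}
As there are finitely many shapes, the barycentric coordinates $b_v\colon X\to[0,1]$ have a common Lipschitz constant $L$. Suppose that $b_v(x)>L\ell(x)$ and $s\in\Sigma$. Then $b_v(sx)>0$ and $b_{sv}(sx)>0$. So $v$ and $sv$ lie in a common simplex. They have the same label, so $sv=v$.

If $\ell(x)$ is small, discard the coordinates of $x$ that are at most $L\ell(x)$ and renormalise the others. This gives a fixed point within $C\ell(x)$ of $x$.

For general $x$, let $x_t$ be the point a fraction $t$ of the way from the nearest fixed point to $x$. Convexity gives $\ell(x_t)\leq t\ell(x)$, while $d(x_t,\Fix H)=t\,d(x,\Fix H)$. Now take $t$ small.
\end{proof}

\begin{lem}\label{ultra}
Let $\Gamma$ act on $X$, and let $x_j\in X$ be such that $d(x_j,sx_j)$ is bounded for each $s\in\Gamma$. Then any ultralimit $X^*$ of $(X,x_j)$ is a CAT(0) polyhedron on which $\Gamma$ acts. A finitely generated subgroup of $\Gamma$ fixes a point of $X^*$ if and only if it fixes a point of $X$.
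\end{lem}

\begin{proof}
Consider sequences of simplices at bounded distance from $x_j$, and identify two sequences if they agree on a set in the ultrafilter. These classes are the simplices of a labelled complex $X'$, and each has one of the shapes of $X$. Taking limits of barycentric coordinates gives an equivariant $1$-Lipschitz surjection $X'\to X^*$.

A geodesic of bounded length in $X$ is a concatenation of boundedly many segments, each contained in a simplex \cite[I.7.28--30]{BH}. Limits of these concatenations show that $X'\to X^*$ is an isometry. Ultralimits of CAT(0) spaces are CAT(0). The last claim follows from the two parts of Lemma~\ref{almost}.
\end{proof}

\subsection{A pluriharmonic map on Teichm\"uller space}

Let $\T$ be the Teichm\"uller space of $S$, of complex dimension $n=\xi(S)$, and let $\overline\T$ be the augmented Teichm\"uller space. For a curve $\gamma$, let $D_\gamma\subset\overline\T$ be the set where $\gamma$ is pinched. Let $D_\gamma^\circ$ be the dense subset where no other curve is pinched. Both are connected, and $D_\gamma/\Gamma_\gamma$ is compact. If $\gamma$ and $\gamma'$ are disjoint then $D_\gamma$ meets $D_{\gamma'}$.

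We use the smooth covers of the Deligne--Mumford compactification constructed by Looijenga \cite{Lo} and by Boggi and Pikaart \cite{BP}. See \cite{HV,HK} for their description as quotients of $\overline\T$. There is a finite-index subgroup $\Gamma_0<\Mod(S)$, acting freely on $\T$, such that $\overline M_0=\overline\T/\Gamma_0$ is a smooth projective variety. The complement $D$ of $\T/\Gamma_0$ is a normal crossing divisor, with the following local structure.

Suppose that exactly $\gamma_1,\dots,\gamma_k$ are pinched at $y\in\overline\T$. The image of $y$ is the centre of a polydisc in which $D=\{z_1\cdots z_k=0\}$. Let $U$ be the component of the preimage of this polydisc that contains $y$. Then $U\cap D_{\gamma_i}$ is the preimage of $\{z_i=0\}$. The set $U\cap\T$ is the universal cover of the complement of $D$ in the polydisc, and its deck group consists of multitwists about the $\gamma_i$. We call $U$ a \emph{chart at $y$}. We always shrink it so that its coordinates extend to a larger polydisc.

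To prove Theorem~\ref{conn} we may replace $\Gamma$ by $\Gamma\cap\Gamma_0$. Put $M=\T/\Gamma$. Fix $N$ such that the $N$th power of each element of $\Gamma_0$ lies in $\Gamma$. In a chart put $w_i=z_i^{1/N}$ for $i\leq k$ and $w_i=z_i$ for $i>k$. Then $U\cap\T$ covers the punctured $w$-polydisc, with deck group contained in each $\Gamma_{\gamma_i}$.

Next we choose a metric. Let $\omega_0$ be a K\"ahler form on $\overline M_0$. Let $s_D$ be the section defining $D$, and choose a Hermitian metric on its line bundle such that $h=-\log|s_D|^2\geq1$. The function $h$ is proper on $M$, and $dd^ch$ extends smoothly to $\overline M_0$. For a large constant $A$, the K\"ahler form $\omega=A\omega_0-dd^c\log h$ on $M$ is comparable to
\begin{equation}\label{metric}
\omega_0+h^{-2}\sqrt{-1}\,\partial h\wedge\bar\partial h.
\end{equation}
The second term has rank at most one. So in a chart the volume density is at most a constant times $1+\sum_{i\leq k}|z_i|^{-2}(\log|z_i|)^{-2}$. Hence $\omega$ has finite volume.

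\begin{prop}\label{exists}
Under the hypotheses of Theorem~\ref{conn}, and after replacing $X$ by an ultralimit as in Lemma~\ref{ultra}, there is a $\Gamma$-equivariant harmonic map $u\colon(\T,\omega)\to X$ with finite energy on $M$ and with $dd^c\Theta_u=0$.
\end{prop}

\begin{proof}
First we find an equivariant map of finite energy. Cover $\overline M_0$ by finitely many polydiscs as above and take a smooth subordinate partition of unity. It lifts to a $\Gamma$-invariant partition of unity $(\psi_U)$ on $\overline\T$, indexed by the charts lying over these polydiscs. The stabiliser of $U$ in $\Gamma$ is virtually generated by commuting powers of Dehn twists, so it fixes a point $q_U$. Choose these points equivariantly, and let $v(x)$ be the barycentre of the measure $\sum_U\psi_U(x)\delta_{q_U}$.

Each point of $\overline\T$ has a neighbourhood meeting the supports of only finitely many $\psi_U$. Barycentres are $1$-Lipschitz for the transport distance \cite[Theorem~6.3]{St}, and $\overline\T/\Gamma$ is compact. So the local Lipschitz constant of $v$ is bounded for $\omega_0$, and hence for $\omega$. Thus $v$ has finite energy on $M$.

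Exhaust $M$ by smooth compact domains, and solve the equivariant Dirichlet problem on each with boundary values $v$. The solutions $u_j$ have energy at most that of $v$. By (H1) they are eventually uniformly Lipschitz on each compact subset of $\T$. In particular Lemma~\ref{ultra} applies to the points $u_j(x_0)$. By (H5) the ultralimit $u$ is an equivariant harmonic map of finite energy.

Let $\chi\geq0$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $\eta_j=\chi(h/j)$. By \eqref{metric} we have $-C\omega\leq dd^c\eta_j\leq C\omega$, with $C$ independent of $j$. Therefore
\[\int_M\eta_j\,dd^c\Theta_u\wedge\omega^{n-2}=\int_M\Theta_u\wedge dd^c\eta_j\wedge\omega^{n-2}\leq C\int_{\{h\geq j\}}\Theta_u\wedge\omega^{n-1}\longrightarrow0.\]
Theorem~\ref{bochner} now gives $dd^c\Theta_u=0$.
\end{proof}

By Lemma~\ref{ultra}, replacing $X$ changes neither the hypotheses nor the conclusion of Theorem~\ref{conn}. We fix this map $u$ for the rest of the section.

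\subsection{Proof of Theorem~\ref{conn}}

Fix $\gamma\in\cV$. We show in three steps that $u$ has a single limit along $D_\gamma$, including the points where other curves are also pinched. For $q\in\Fix\Gamma_\gamma$ put $f_q=d(u,q)$. This function is $\Gamma_\gamma$-invariant, and it is plurisubharmonic by Proposition~\ref{pluri}.

\begin{lem}\label{constant}
In a chart at a point of $D_\gamma$, the function $f_q$ descends to the punctured $w$-polydisc and extends plurisubharmonically to the whole polydisc. The number
\[c(q)=\limsup_{x\to y,\ x\in\T}f_q(x)\]
is finite and independent of $y\in D_\gamma$.
\end{lem}

\begin{proof}
The function descends because it is $\Gamma_\gamma$-invariant. As $\Theta_u$ is semipositive and $\omega$ dominates a multiple of $\omega_0$, we have $\int_M\Theta_u\wedge\omega_0^{n-1}<\infty$. Fix $i\leq k$. By Fubini's theorem and the conformal invariance of energy in real dimension two, $f_q$ has finite Dirichlet integral on almost every punctured disc in the $w_i$-direction.

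On such a disc, the mean of $f_q$ over the circle $|w_i|=e^{-s}$ is a convex function of $s$ with square-integrable derivative. So it is non-increasing. Since $f_q\geq0$, the mean value inequality on discs of radius $|w_i|/2$ shows that $f_q$ is bounded near the puncture. It therefore extends subharmonically, and inside a fixed circle it is at most its maximum on that circle. By continuity this last inequality holds on every punctured disc in the $w_i$-direction.

Applying this for $i=1,\dots,k$ in turn shows that $f_q$ is locally bounded near the divisor. So it extends plurisubharmonically, and the values of the extension are the upper limits.

These values define an upper semicontinuous $\Gamma_\gamma$-invariant function on $D_\gamma$. It attains its maximum, by cocompactness. The set where it does so is closed, and it is open by the maximum principle in the charts. As $D_\gamma$ is connected, the function is constant.
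\end{proof}

In a chart at a point of $D_\gamma^\circ$, put $\zeta=\log w_1$ and $z=(z_2,\dots,z_n)$. These are holomorphic coordinates on $U\cap\T$. Call a sequence $x_j\in\T$ \emph{normal} if it converges to a point of $D_\gamma^\circ$ and $\zeta(x_j)+j$ is bounded in such a chart containing the limit. Two local equations for the divisor differ by a non-vanishing holomorphic factor. So normality does not depend on the chart, and it is preserved by $\Gamma_\gamma$.

\begin{lem}\label{normal}
If $(x_j)$ and $(x_j')$ are normal then $d(u(x_j),u(x_j'))\to0$.
\end{lem}

\begin{proof}
Work first in one chart at a point of $D_\gamma^\circ$. By Proposition~\ref{pluri}, $u$ is harmonic for the flat metric $|d\zeta|^2+|dz|^2$. Its energy density $e$ is periodic in $\mathrm{Im}\,\zeta$. Pick $q\in\Fix\Gamma_\gamma$, and write $\bar e(s,z)$ and $\bar f(s,z)$ for the means of $e$ and $f_q^2$ over the circle $\mathrm{Re}\,\zeta=-s$.

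The circular means of a subharmonic function converge to its value at the centre. So by Lemma~\ref{constant}, $\bar f(s,z)\to c(q)^2$ as $s\to\infty$, and the convergence is bounded when $z$ stays in a compact set. For a test function $\eta(s,z)\geq0$ and large $j$, (H3) gives
\[2\int\eta(s,z)\,\bar e(s+j,z)\leq\int\Delta\eta(s,z)\,\bar f(s+j,z)\longrightarrow c(q)^2\int\Delta\eta=0.\]
Thus the energies of the maps $(\zeta,z)\mapsto u(\zeta-j,z)$ tend to zero on compact sets. By (H1) so do their Lipschitz constants.

This proves the lemma when both limits lie in one chart. The conclusion defines an equivalence relation on normal sequences, and $D_\gamma^\circ$ is connected, so the general case follows.
\end{proof}

\begin{lem}\label{limit}
There is $q_\gamma\in X$ such that $u(x)\to q_\gamma$ whenever $x\in\T$ tends to a point of $D_\gamma$.
\end{lem}

\begin{proof}
In a chart at a point of $D_\gamma^\circ$, let $x_j$ be the point with $\zeta=-j$ and $z=0$. For each $s\in\Gamma_\gamma$ the sequence $(sx_j)$ is normal, so $d(u(x_j),su(x_j))\to0$. By Lemma~\ref{almost} there are $q_j\in\Fix\Gamma_\gamma$ with $d(u(x_j),q_j)\to0$.

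Let $x_j'$ maximise $f_{q_j}$ on the set given by $z=0$, $\mathrm{Re}\,\zeta=-j$ and $0\leq\mathrm{Im}\,\zeta\leq2\pi$. The sequence $(x_j')$ is normal. The maximum principle on the disc $z=0$ and Lemma~\ref{normal} give
\[c(q_j)\leq f_{q_j}(x_j')\leq d(u(x_j'),u(x_j))+d(u(x_j),q_j)\longrightarrow0.\]
By the triangle inequality, $|c(q)-c(q')|\leq d(q,q')\leq c(q)+c(q')$. So the $q_j$ converge to a point $q_\gamma\in\Fix\Gamma_\gamma$ with $c(q_\gamma)=0$. By Lemma~\ref{constant} this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conn}]
If $\gamma,\gamma'\in\cV$ are disjoint then $D_\gamma$ meets $D_{\gamma'}$, so $q_\gamma=q_{\gamma'}$. By connectivity, $q_\gamma$ is independent of $\gamma\in\cV$. Equivariance of $u$ gives $sq_\gamma=q_{s\gamma}$ for $s\in\Gamma$. So $\Gamma$ fixes this point.
\end{proof}

\section{Complexes with no polyhedral CAT(0) model}\label{apps}

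In this section we prove Theorems~\ref{main}, \ref{models} and~\ref{closed}.

\subsection{Reduction to complexity one}

Our subsurfaces are connected, have negative Euler characteristic, and have essential non-peripheral boundary curves. Two boundary curves may be isotopic in $S$, and $S$ counts as a subsurface.

Let a finite-index subgroup $\Gamma<\Mod(S)$ act on a CAT(0) polyhedron $X$. Call a subsurface $W$ \emph{elliptic} if $\Gamma\cap G_W$ fixes a point. If each power of a Dehn twist in $\Gamma$ fixes a point, then every pair of pants is elliptic.

\begin{lem}\label{step}
Suppose that each power of a Dehn twist in $\Gamma$ fixes a point. Let $\xi(W)\geq2$, and let $\cV$ be a non-empty $G_W$-invariant set of curves spanning a connected subcomplex of $\mathcal C(W)$. If cutting $W$ along any one curve of $\cV$ gives only elliptic pieces, then $W$ is elliptic.
\end{lem}

\begin{proof}
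The boundary twists generate a central subgroup $Z<G_W$, and $G_W/Z$ is the pure mapping class group of the interior of $W$ \cite[Sections~3.6 and 4.4]{FM}. The fixed set $X'$ of $\Gamma\cap Z$ is a non-empty convex subcomplex, so it is a CAT(0) polyhedron. The finite-index subgroup $(\Gamma\cap G_W)/(\Gamma\cap Z)$ of $G_W/Z$ acts on $X'$, and its powers of Dehn twists have bounded orbits.

The stabiliser in $G_W$ of $\gamma\in\cV$ is virtually the product of the commuting groups $G_{W'}$, where $W'$ runs over the pieces of $W$ cut along $\gamma$. So its intersection with $\Gamma$ has bounded orbits, and fixes a point of $X'$. Now apply Theorem~\ref{conn} to the interior of $W$ and the action on $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (1) implies (2). Also (2) implies (3), because $G_Y$ fixes a boundary curve of $Y$.

Assume (3). Every curve lies in a subsurface of complexity one, so each power of a Dehn twist in $\Gamma$ fixes a point. Thus all subsurfaces of complexity at most one are elliptic. When $\xi(W)\geq2$ the complex $\mathcal C(W)$ is connected. By Lemma~\ref{step} and induction on complexity, every subsurface is elliptic. In particular $S$ is, and $G_S$ has finite index in $\Mod(S)$.
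\end{proof}

\subsection{Curves, arcs, discs, splittings and factors}

\begin{proof}[Proof of Theorem~\ref{models}]
A subgroup has bounded orbits in $K$ if and only if it has bounded orbits in a model for $K$. By Theorem~\ref{main} it therefore suffices to find a surface $S$ with $\xi(S)\geq2$ and a homomorphism $\Mod(S)\to G$ such that $\Mod(S)$ has unbounded orbits in $K$, while $G_Y$ has bounded orbits whenever $\xi(Y)=1$.

(1) The group $G_Y$ fixes a boundary curve of $Y$, and $\Mod(S)$ has unbounded orbits \cite{MM}.

(2) The subsurface $Y$ contains at most three punctures, so some complementary component contains a puncture. That component is not a once-punctured disc, so it contains an essential arc. This arc is fixed by $G_Y$. The orbits of $\Mod(S)$ are unbounded because there is a coarsely equivariant, coarsely Lipschitz map $\mathcal A(S)\to\mathcal C(S)$.

(3) and (4) Take $S=S_{0,n+1}$ and replace its punctures by boundary circles, which isotopies may rotate. Then $\Mod(S)$ maps to the mapping class group of the handlebody $S\times[0,1]$, and to $\mathrm{Out}(\pi_1S)=\mathrm{Out}(F_n)$. An arc determines a disc and a free splitting, equivariantly. Both of these maps from $\mathcal A(S)$ have coarsely Lipschitz left inverses, by \cite[Section~3.2]{We} and \cite{BI}. So the claims about orbits follow from (2).

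(5) Take $S=S_{g,1}$ with $2g=n$. Every essential non-peripheral curve lies in a proper free factor of $\pi_1S$. Its stabiliser preserves the conjugacy class of the smallest such factor, so $G_Y$ fixes a vertex. Pseudo-Anosov classes of $S$ are fully irreducible \cite{BeHa}, so they have unbounded orbits \cite{BF}.
\end{proof}

\subsection{Closed surfaces}

Now let $S$ be closed of genus $g\geq3$, and let $\Gamma=\Mod(S)$ act on a CAT(0) polyhedron $X$. The action is semisimple \cite{Br1}, so every Dehn twist fixes a point \cite[Theorem~B]{Br2}.

As in Bridson's dimension bound \cite{Br3}, we exploit many commuting conjugates of one subgroup. Some four-holed spheres overlap all of their translates, so we must first show that these can be ignored.

\begin{lem}\label{lantern}
If the four-holed spheres with connected complement are elliptic, then all four-holed spheres in $S$ are elliptic.
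\end{lem}

\begin{proof}
We use induction on the number of components of $S\setminus Y$, counting annuli. Suppose that there are at least two.

We can name the boundary curves of $Y$ as $a,b,c,d$ so that the component $Z$ adjacent to $d$ has positive genus and is adjacent to neither $a$ nor $b$. Indeed, any component with a single boundary curve will do. If there is none, then there are two components with two boundary curves each, and one of them has positive genus because $g\geq3$.

Choose a pair of pants in $Z$ with boundary $d,d_1,d_2$ whose complement in $Z$ is connected. This complement may be an annulus. Adding the pair of pants to $Y$ gives a five-holed sphere $W$ with boundary $a,b,c,d_1,d_2$. It has as many complementary components as $Y$.

A curve in $W$ cuts it into a four-holed sphere and a pair of pants. Call the two boundary curves of $W$ in that pair of pants the \emph{type} of the curve. If they are adjacent to different components of $S\setminus W$, then the four-holed sphere has fewer complementary components than $Y$, and so it is elliptic. This applies to the types $\{a,d_1\}$ and $\{b,d_2\}$. It also applies to $\{a,c\}$ if $c$ is adjacent to $Z$, and to $\{c,d_1\}$ otherwise. In either case we can number the boundary curves so that these three types are $\{1,2\}$, $\{3,4\}$ and $\{5,1\}$.

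Let $\cV$ be the set of all curves of these three types. By Lemma~\ref{step} it suffices to show that $\cV$ spans a connected subcomplex, for then $W$ is elliptic and so is $Y$.

Let $\alpha_{12},\alpha_{23},\alpha_{34},\alpha_{45},\alpha_{51}$ be the standard curves surrounding cyclically consecutive holes. Their twists generate the pure mapping class group of the five-punctured sphere. Indeed, that group is the pure braid group on four strands modulo its centre. Three of its standard generators are among our twists. Two lantern relations then give the generators of types $\{1,3\}$ and $\{2,4\}$, and the triviality of the full twist gives the last one.

The curves $\alpha_{12},\alpha_{34},\alpha_{51}$ form a path in $\mathcal C(W)$, and each of the five twists fixes a vertex of this path. So the union of the translates of the path is connected. Its vertex set is $\cV$.
\end{proof}

We say that a finitely generated group of isometries has \emph{almost fixed points} if, for each $\epsilon>0$, some point is moved less than $\epsilon$ by every generator.

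\begin{lem}\label{flats}
Let $H_1,\dots,H_k$ be pairwise commuting groups of isometries of a complete CAT(0) space $X$. Suppose that each is generated by finitely many isometries which individually have fixed points, and that no $H_i$ has almost fixed points. Then $X$ almost contains $\R^k$.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $\Sigma$ be the union of the given generating sets of $H_2,\dots,H_k$, and let $H$ be the group it generates. For large $R$ the set
\[B=\{x\in X: d(x,\Fix s)\leq R\text{ for all }s\in\Sigma\}\]
is non-empty. It is convex and $H_1$-invariant. As $H_1$ has no fixed point, $B$ is unbounded.

Choose segments in $B$ with lengths tending to infinity, and let $X^*$ be an ultralimit of $X$ based at their midpoints. The segments converge to a line. The group $H$ acts on $X^*$. Each $s\in\Sigma$ has a fixed point there, and moves every point of the line by at most $2R$.

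So $H$ preserves the union of all lines parallel to this one. That union splits as $\R\times X_1$, where $X_1$ is complete and CAT(0) \cite[II.2.14]{BH}. The action preserves the splitting and is by translations on $\R$. These translations are trivial, because each generator has bounded orbits.

The generators also have bounded orbits in $X_1$, so they have fixed points there. No $H_i$ with $i\geq2$ has almost fixed points in $X_1$, since it would then have them in $X^*$ and hence in $X$. By induction $X_1$ almost contains $\R^{k-1}$. So $X^*$ almost contains $\R^k$, and therefore so does $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
Suppose that there is no fixed point. By Theorem~\ref{main} and Lemma~\ref{lantern} there is a non-elliptic subsurface $Y$ which is either a one-holed torus or a four-holed sphere with connected complement. Each of these two kinds of subsurface forms a single $\Mod(S)$-orbit.

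The surface $S$ contains $g$ disjoint one-holed tori. It is also the union of $g-1$ four-holed spheres arranged in a cycle, each glued to the next along two curves, and each of these has connected complement. So in both cases $G_Y$ has $g-1$ pairwise commuting conjugates. Each is generated by finitely many Dehn twists, and by Lemma~\ref{almost} none has almost fixed points. By Lemma~\ref{flats}, $X$ almost contains $\R^{g-1}$.

Finally, large Euclidean squares violate Gromov's four-point condition. So a Gromov hyperbolic space does not almost contain $\R^2$.
\end{proof}

\end{document}
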